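\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the parity problem for twin almost primes in $\FF_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $q$ be any power of an odd prime $p$, and let $h\in\FF_q[T]$ be non-zero. We prove that $\mu(f)\mu(f+h)$ cancels over the polynomials $f$ of degree $n$ for which $f(f+h)$ has no prime factor of degree at most $y$, in the full range $y=o(n)$. This breaks the parity barrier for twin almost primes over every finite field of odd characteristic, with no largeness assumption on $q$. We prove the same for any number of shifts lying in $\FF_q[T^p]$, and we give an application to tuples of almost primes with prescribed parities. Our results come from writing $\mu$ as a quadratic character along certain lines, and from showing that a positive proportion of these lines have smooth conductor.
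\end{abstract}

\section{Introduction}
Let $q$ denote a power of an odd prime $p$, let $A=\FF_q[T]$, and let $\MM_n$ be the set of monic polynomials of degree $n$. A \textit{prime} is a monic irreducible polynomial, and $\mu$ is the M\"obius function of $A$. Fix distinct $h_1,\ldots,h_K\in A$ that are \textit{admissible}, meaning that they miss a residue class modulo every prime. For an integer $y\geq 0$ and for $1\leq k\leq K$, put
$$
\RR(n,y)=\{f\in\MM_n:\ (f+h_1)\cdots(f+h_K)\text{ has no prime factor of degree}\leq y\}
$$
and
\begin{equation}\label{defS}
S(n,y)=\frac{1}{|\RR(n,y)|}\sum_{f\in\RR(n,y)}\mu(f+h_1)\cdots\mu(f+h_k).
\end{equation}
One expects that
\begin{equation}\label{conj}
S(n,y)\rightarrow 0\quad\text{as }n\rightarrow\infty\text{ and }y/n\rightarrow 0.
\end{equation}
Some restriction on $y$ is needed, since all the $f+h_i$ are prime once $y\geq n/2$.

For $y=0$, the statement \eqref{conj} is Chowla's conjecture. When $y=n/u$ with $u$ large but fixed, each $f+h_i$ has fewer than $u$ prime factors, and $\RR(n,y)$ has density of order $n^{-K}$. The bound $o(q^n)$ predicted by Chowla says nothing about so thin a set. In this range \eqref{conj} is the \textit{parity problem} of sieve theory. A sieve can count the almost prime pairs $f, f+h$, but it cannot exclude that the numbers of prime factors of $f$ and $f+h$ always have opposite parity. This is the standard obstruction to detecting twin primes; see \cite[Section 8]{Polymath}.

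Carmon and Rudnick \cite{CR} proved Chowla's conjecture in the limit $q\rightarrow\infty$ with $n$ fixed. For fixed $q$, Klurman, Mangerel, and Ter\"av\"ainen \cite{KMT} proved the case $k=2$, $y=0$ on average over $n$. Infinitely many twin primes are known for certain special shifts \cite{Pollack, CHLPT}, by arguments that do not estimate \eqref{defS}. Sawin and Shusterman \cite{SS} proved Chowla's conjecture with a power saving, uniformly in arithmetic progressions, provided that
\begin{equation}\label{largeq}
q>p^2k^2e^2.
\end{equation}
Together with the fundamental lemma of the sieve, their theorem gives \eqref{conj} for such $q$. Condition \eqref{largeq} excludes all the fields $\FF_p$ and $\FF_{p^2}$, and for a given $q$ it allows only finitely many $k$. Here we settle \eqref{conj} for pairs over every field of odd order. Note that every pair is admissible, as $q\geq 3$.

\begin{theorem}\label{THM1}
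Let $q$ be any odd prime power, let $h\in A$ be non-zero, and define $S(n,y)$ as in \eqref{defS} with $k=K=2$, $h_1=0$, and $h_2=h$. There is a constant $c>0$ such that for all sufficiently large $u$ we have
\begin{equation}\label{mainbound}
\limsup_{n\rightarrow\infty}\ \max_{0\leq y\leq n/u}|S(n,y)|\leq \exp(-cu).
\end{equation}
In particular, \eqref{conj} holds.
\end{theorem}

We can also treat correlations of arbitrary order. Call $h_1,\ldots,h_k$ \textit{aligned} if there is a non-zero $h\in A$ such that $h_i-h_1\in h\,\FF_q[T^p]$ for all $i\leq k$. Any two polynomials are aligned, and so are any elements of $\FF_q[T^p]$.

\begin{theorem}\label{THM2}
Let $q$ be any odd prime power, let $h_1,\ldots,h_K$ be admissible, and suppose that $h_1,\ldots,h_k$ are aligned. Then there is a constant $c>0$ such that \eqref{mainbound} holds for all sufficiently large $u$.
\end{theorem}

Thus in every admissible tuple of almost primes the parities are asymptotically pairwise independent. In an aligned tuple they are jointly independent.

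\begin{corollary}\label{COR}
Let $q$ be any odd prime power, let $h_1,\ldots,h_k$ be admissible and aligned, and take $K=k$. Let $\epsilon>0$. If $u$ is large enough, and $n$ is large enough in terms of $u$, then each sign pattern in $\{\pm1\}^k$ is taken by $(\mu(f+h_i))_{i\leq k}$ on a proportion of $\RR(n,\lfloor n/u\rfloor)$ that is within $\epsilon$ of $2^{-k}$. In particular, for a suitable constant $u$, there are $\gg q^n/n^k$ polynomials $f\in\MM_n$ such that each $f+h_i$ has fewer than $u$ prime factors, and the number of these factors has an arbitrarily prescribed parity for each $i$.
\end{corollary}

We do not obtain a rate of convergence in $n$, and we do not produce twin primes. Three or more shifts that are not aligned remain out of reach, for a reason explained in Section~\ref{comment}.

\section{Main strategy}\label{strategy}
By Pellet's formula, $\mu(f)$ is the Jacobi symbol $(f'/f)$ up to a sign. It therefore becomes a Dirichlet character when $f$ is translated by $p$-th powers. This was observed by Conrad, Conrad, and Gross \cite{CCG}, and it is the starting point of \cite{SS}. Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR} treat the spin $(\sigma\alpha/\alpha)$ in the same way, translating $\alpha$ by rational integers. In both settings the resulting character sums are very short, and \eqref{largeq} is the condition under which \cite{SS} can bound them.

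Short sums to \textit{smooth} moduli can be bounded for every $q$, by the method of Graham and Ringrose \cite{GR}. Heath-Brown \cite{HB} exploited this kind of estimate by keeping only those parameters for which the modulus factors well. Discarding parameters is harmless when one wants a lower bound, but we want a mean value. We therefore translate $f$ in many different directions. We show that the lines with smooth modulus make up a positive proportion of all lines, and that almost all lines see the same local averages. Cancellation on the smooth lines then forces cancellation overall.

Theorem~\ref{THM1} is a case of Theorem~\ref{THM2}, so we set up the proof of the latter. Write
$$
B=\FF_q[T^p]=\{s^p: s\in A\},\qquad A_n=\{x\in A:\deg x<n\},\qquad |x|=q^{\deg x}.
$$
After translating $f$, we may assume that
$$
h_1=0,\qquad h_i=hb_i\quad(i\leq k),\qquad h\text{ is monic},\qquad b_i\in B.
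$$
Constants may depend on $q$, $h$, and the $h_i$. Throughout, $0\leq y\leq n/u$ and $u\geq u_0$, where $u_0$ is a large constant, and all estimates are uniform in $y$. On $\MM_n$ we define
$$
F(f)=\prod_{i\leq k}\mu(f+h_i),\qquad \Pi(f)=\prod_{i\leq K}(f+h_i),\qquad \nu=\frac{q^n}{|\RR(n,y)|}\one_{\RR(n,y)}.
$$
With $\EE$ denoting the uniform average, we have $\EE\nu=1$ and $S(n,y)=\EE\nu F$.

For an integer $j>\deg h$, let $M_j$ be the least common multiple of the monic polynomials of degree at most $j$; thus $h\mid M_j$. A \textit{$j$-cell} in $\MM_n$ is a coset of the group
$$
Z_j(n)=\{x\in A_{n-j}: M_j\mid x\}.
$$
If $J\geq j$, the $J$-cells refine the $j$-cells. For a function $\varphi$ on $\MM_n$, let $\varphi^{[j]}(f)$ be the average of $\varphi$ over the $j$-cell of $f$. We always assume that $n$ is large in terms of $u$ and of the indices $j, J$ in use.

Our moduli will be values of the Wronskian
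$$
W(z)=hz'-h'z.
$$
The map $W$ is $B$-linear, and $W(hx)=h^2x'$. In particular, $W$ vanishes on $hB$.

\begin{prop}\label{PropSmooth}
There are constants $\rho>0$ and $0<\theta<\eta<1/(10p)$, depending only on $q$, with the following property. Call a non-zero $w\in A$ \emph{$N$-friable} if
\begin{enumerate}
\item[(i)] every prime factor of $w$ has degree at most $(1/p-\eta)N$, and
\item[(ii)] some prime of degree between $\theta N$ and $\eta N/2$ divides $w$ exactly once.
\end{enumerate}
If $N$ is large in terms of $j$ and $h$, then $W(z)$ is $N$-friable for a proportion at least $\rho$ of the $z$ in each $j$-cell in $\MM_N$.
\end{prop}

We now choose the lines. Given $j$, set
$$
\ell=p\left\lfloor\frac{\eta n}{4p}\right\rfloor,\qquad N=n+\ell,\qquad L=\left\lfloor\frac{n-j-(p-1)\ell-\deg h}{p}\right\rfloor-\deg M_j.
$$
Then $L=N/p-\ell+O_j(1)$, and hence
\begin{equation}\label{Llong}
L\geq (1/p-\eta)N+\eta N/2.
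\end{equation}
The polynomial $m_0=1+(M_jT^{\ell/p-\deg M_j})^p$ lies in $B\cap\MM_\ell$. We let $m$ range over the cell $m_0+Z_j(\ell)$, so that $m\equiv1\bmod M_j$, and we put
$$
\Lambda_m=\{hm^{p-1}(M_jt)^p: t\in A_L\}.
$$
This is a subgroup of $Z_j(n)$, and its cosets are our lines. For $f\in\MM_n$, define $\Gamma_j(m,f)=1$ if
\begin{equation}\label{good}
m\text{ is squarefree},\quad \gcd(m,\Pi(f))=1,\quad W(m(f+h_i))\text{ is $N$-friable for all }i\leq k,
\end{equation}
and $\Gamma_j(m,f)=0$ otherwise. Since $\Lambda_m\subset mA$ and $m\Lambda_m\subset hB$, the function $\Gamma_j(m,\cdot)$ is constant on cosets of $\Lambda_m$. Any average involving $\Gamma_j$ is taken over both $m$ and $f$.

We need three facts about $\Gamma_j$. The first is that $F$ cancels on the lines it selects.

\begin{prop}\label{PropCancel}
There is a constant $\delta>0$ such that, for every function $\sigma:\MM_n\rightarrow[-1,1]$ that is constant on $j$-cells,
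$$
\EE\,\Gamma_j\nu F\sigma\ll\exp(-\delta u).
$$
Neither $\delta$ nor the implied constant depends on $j$.
\end{prop}

The second is that $\Gamma_j$ detects almost nothing beyond averages over cells.

\begin{prop}\label{PropSample}
For every $j$ and every $\tau>0$ there is $J=J(j,\tau)>j$ such that, for every function $\varphi$ on $\MM_n$ with $|\varphi|\leq2\nu$,
$$
\left|\EE\,\Gamma_j\,(\varphi-\varphi^{[J]})\right|\leq\tau.
$$
\end{prop}

The third is that there are many selected lines in each cell. It is essential that the constant below does not decay with $j$.

\begin{prop}\label{PropPos}
There are constants $c_1>0$ and $j_0$ such that, for all $J\geq j\geq j_0$ and every real function $\sigma$ that is constant on $j$-cells,
$$
\EE\,\Gamma_j\nu^{[J]}\sigma^2\geq c_1\,\EE\,\nu\sigma^2.
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{THM2}]
We use an energy increment argument. Let $\sigma_j=(\nu F)^{[j]}/\nu^{[j]}$, with $\sigma_j=0$ where $\nu^{[j]}=0$. This is the conditional expectation of $F$ on $j$-cells for the probability measure with density $\nu$. Hence $|\sigma_j|\leq1$, and for $J\geq j$ we have
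$$
S(n,y)^2\leq\EE\nu\sigma_j^2\leq1,\qquad \EE\nu(\sigma_J-\sigma_j)^2=\EE\nu\sigma_J^2-\EE\nu\sigma_j^2.
$$
Fix $u$ and $\tau>0$. Starting from $j_0$, define $j_{i+1}=J(j_i,\tau)$ for $0\leq i<\lceil\tau^{-2}\rceil$. This finite sequence does not depend on $n$ or $y$. For each large $n$ and each $y$, some consecutive pair $(j,J)=(j_i,j_{i+1})$ satisfies $\EE\nu(\sigma_J-\sigma_j)^2\leq\tau^2$, and so $\EE\nu|\sigma_J-\sigma_j|\leq\tau$. Note that
$$
(\nu\sigma_j^2)^{[J]}=\nu^{[J]}\sigma_j^2\qquad\text{and}\qquad(\nu(F-\sigma_J)\sigma_j)^{[J]}=0.
$$
Proposition~\ref{PropPos} and two applications of Proposition~\ref{PropSample} therefore give
$$
c_1S(n,y)^2\leq\EE\,\Gamma_j\nu^{[J]}\sigma_j^2\leq\EE\,\Gamma_j\nu\sigma_j^2+\tau\leq\EE\,\Gamma_j\nu\sigma_J\sigma_j+2\tau\leq\EE\,\Gamma_j\nu F\sigma_j+3\tau.
$$
By Proposition~\ref{PropCancel}, the right-hand side is at most $O(\exp(-\delta u))+3\tau$. Letting $n\rightarrow\infty$ and then $\tau\rightarrow0$, we obtain \eqref{mainbound} with $c=\delta/3$ for large $u$.
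\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
Let $y=\lfloor n/u\rfloor$. Lemma~\ref{cells} below gives $|\RR(n,y)|\gg q^n/n^k$, while only $O(q^{n-y})$ elements $f$ of $\RR(n,y)$ have some $f+h_i$ not squarefree. For the other elements, the indicator of the pattern $(\varepsilon_i)$ is $2^{-k}\prod_i(1+\varepsilon_i\mu(f+h_i))$. Expand the product and apply Theorem~\ref{THM2} to each non-empty subset of the shifts.
\end{proof}

\section{Symbols and sieves}
\subsection{Preliminaries}
The letter $P$ always denotes a prime, and $v_P$ is the associated valuation. The prime polynomial theorem gives $\sum_{\deg P=d}|P|^{-1}=1/d+O(q^{-d/2})$.

Extend $|\cdot|$ to $\FF_q((1/T))$, and let $\|\xi\|$ be the absolute value of the fractional part of $\xi$. Let $\psi(\xi)$ be a fixed non-trivial additive character of $\FF_q$, evaluated at the coefficient of $T^{-1}$ in $\xi$. Every character of $A_n$ has the form $x\mapsto\psi(\xi x)$, and this character is trivial if and only if $\|\xi\|<q^{-n}$. Also $\psi(\xi')=1$ for all $\xi$.

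Let $\chi_P$ be the quadratic character modulo $P$, and for monic $x$ let $(a/x)=\prod_{P\mid x}\chi_P(a)^{v_P(x)}$. Pellet's formula (see \cite{CCG, SS}) and quadratic reciprocity \cite[Chapter 3]{Rosen} state that, for monic $x$ of positive degree and $a\neq0$,
\begin{equation}\label{pellet}
\mu(x)=\pm\left(\frac{x'}{x}\right),\qquad \left(\frac{a}{x}\right)=\pm\prod_{P\mid a}\chi_P(x)^{v_P(a)}.
\end{equation}
The first sign depends only on $\deg x$, and the second only on $a$ and $\deg x$.

We use Weil's bound \cite[Theorem 5.41]{LN} in the following form. If a polynomial $G$ over $A/P$ has a simple root and at most $s$ distinct roots in an algebraic closure, then $|\sum_{x\bmod P}\chi_P(G(x))|\leq s|P|^{1/2}$.

\subsection{Almost primes in cells}
The next statement is the fundamental lemma of the sieve \cite[Lemma 6.8]{Opera}. Its proof uses only an ordering of the primes by norm and Mertens' estimate, and so it applies unchanged in $A$.

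\begin{lemma}\label{FL}
Let $g$ be multiplicative, with $0\leq g(P)\leq\min(K,|P|-1)/|P|$. There is $s_0=s_0(q,K)$ with the following property. Let $\mathcal{P}$ be a set of primes of degree at most $Y$, where $Y\geq1$, and let $D\geq s_0Y$. Then there are weights $\lambda_d^{\pm}\in[-1,1]$, supported on squarefree products $d$ of primes in $\mathcal{P}$ with $\deg d\leq D$, such that
$$
\sum_{d\mid a}\lambda_d^-\leq\one_{P\nmid a\text{ for all }P\in\mathcal{P}}\leq\sum_{d\mid a}\lambda_d^+\qquad(a\in A)
$$
and
$$
\sum_d\lambda_d^{\pm}g(d)=\left(1+O_{q,K}(\exp(-D/Y))\right)\prod_{P\in\mathcal{P}}(1-g(P)).
$$
\end{lemma}

For squarefree $d$, let $g(d)$ be the proportion of classes $f$ modulo $d$ with $d\mid\Pi(f)$. By admissibility, $g$ satisfies the hypothesis of Lemma~\ref{FL}. Put
$$
V(r)=\prod_{\deg P\leq r}(1-g(P))\gg(r+1)^{-K},\qquad \omega_j(f)=\prod_{\deg P\leq\min(j,y)}\frac{\one_{P\nmid\Pi(f)}}{1-g(P)}.
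$$
The function $\omega_j$ is constant on $j$-cells.

\begin{lemma}\label{cells}
We have $|\RR(n,y)|\asymp V(y)q^n$ and $\frac12\omega_j\leq\nu^{[j]}\leq2\omega_j$.
\end{lemma}

\begin{proof}
A $j$-cell on which $\omega_j=0$ does not meet $\RR(n,y)$. Any $j$-cell is equidistributed modulo each $d$ that is coprime to $M_j$ and has degree at most $n/4$. Apply Lemma~\ref{FL} to the primes with $j<\deg P\leq y$, taking $Y=n/u$ and $D=n/4$. It shows that $\RR(n,y)$ has density $(1+O(\exp(-u/4)))V(y)\omega_j$ in each $j$-cell, with an implied constant independent of $j$. Since $\EE\omega_j=1$ and $u\geq u_0$, both claims follow.
\end{proof}

\subsection{The formula for $\mu$ along a line}
\begin{lemma}\label{formula}
Let $z$ be monic, with $\deg z>\deg h$ and $W(z)\neq0$. There is $\varepsilon\in\{0,\pm1\}$ such that
$$
\mu(z+hb)=\varepsilon\prod_{P\mid W(z),\ P\nmid h}\chi_P(z+hb)^{v_P(W(z))}
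$$
for all $b\in B$ with $h\mid b$ and $\deg(hb)<\deg z$.
\end{lemma}

\begin{proof}
Put $d=\gcd(z,h)$, $h_0=h/d$, and $x=(z+hb)/d=z/d+h_0b$. Then $x$ is monic and coprime to $h_0$. Neither its degree nor its class modulo $h$ depends on $b$. In particular $\gcd(d,x)$ does not depend on $b$, so $\mu(z+hb)=\varepsilon_0\mu(x)$ for a fixed $\varepsilon_0\in\{0,\pm1\}$.

The polynomial $w=h_0x'-h_0'x=W(z+hb)/d^2=W(z)/d^2$ is also independent of $b$, and $h_0w\equiv h_0^2x'\bmod x$. By \eqref{pellet},
$$
\mu(x)=\pm\left(\frac{h_0w}{x}\right)=\pm\prod_{P\mid h_0w}\chi_P(x)^{v_P(h_0w)},
$$
with signs independent of $b$. The factors with $P\mid h$ do not depend on $b$. For $P\nmid h$ we have $v_P(h_0w)=v_P(W(z))$ and $\chi_P(x)=\chi_P(d)\chi_P(z+hb)$.
\end{proof}

\subsection{A comment on aligned shifts}\label{comment}
The $k$ moduli in \eqref{good} must be smooth simultaneously, and their product is far too large for a sieve to handle. Multiplying by $m$ turns the fixed pattern $f+h_i$ into a pattern $z+mh_i$ with a free difference. (Dilations are used for a related purpose in Hildebrand's work \cite{Hildebrand} on consecutive smooth numbers.) A Szemer\'edi-type theorem then applies, but only if the difference is allowed to be highly divisible. On the other hand, $m$ must be squarefree if every coset $z+hB$ is to contain a multiple of $m$.

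Alignment reconciles the two requirements. If $m=m_0+a$, then $m_0h_i\in hB$, and so
\begin{equation}\label{key}
W(z+mh_i)=W(z+ah_i)\qquad(i\leq k).
\end{equation}
Thus $a$ can be highly divisible while $m$ is squarefree. We have no substitute for \eqref{key} when the shifts are not aligned.

\section{Construction of smooth Wronskians}
In this section we prove Proposition~\ref{PropSmooth}. Put $M=M_j^p\in B$ and $N'=N-j-\deg M$. A $j$-cell in $\MM_N$ is a disjoint union of sets $z_0+MA_{N'}$, and it suffices to treat one such set. Let $x$ be uniformly distributed in $A_{N'}$, and write
$$
w=W(z_0+Mx)=W(z_0)+MW(x).
$$
The symbol $\PP$ refers to this distribution, and the terms $o(1)$ below are uniform in $z_0$.

If $W(x)=0$, then $x/h\in\FF_q(T^p)$. The kernel of $W$ on $A$ is therefore a free $B$-module of rank one, and
\begin{equation}\label{kernel}
|\{x\in A_{N'}:W(x)=0\}|\leq q^{N'/p+1}.
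\end{equation}

\subsection{The level of distribution}
\begin{lemma}\label{level}
For each fixed $\eta>0$ we have
$$
\sum_{D}\left|\PP(D\mid w)-\frac{1}{|D|}\right|=o(1),
$$
where $D$ runs over the monic squarefree polynomials coprime to $M$ with $\deg D\leq(1-1/p-\eta)N$. Moreover, if $P\nmid M$ and $\deg P\leq N/4$, then $\PP(P^2\mid w)=|P|^{-2}$ for large $N$.
\end{lemma}

\begin{proof}
Let $X$ be the group of those $\xi$ modulo $A$ for which $\psi(\xi W(x))=1$ for all $x\in A_{N'}$. Let $r(D_1)$ be the number of fractions in $X$ with exact denominator $D_1$. Multiplication by $M$ permutes $D^{-1}A/A$, so orthogonality of characters gives
\begin{equation}\label{orth}
\left|\PP(D\mid w)-\frac1{|D|}\right|\leq\frac1{|D|}\sum_{D_1\mid D,\ D_1\neq1}r(D_1).
\end{equation}

Suppose that $\xi\in X$ has exact denominator $D_1\neq1$, where $D_1$ is squarefree and coprime to $M$, and let $\Delta=\deg D_1$. For $s\in A_{N'-\deg h}$ we have
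$$
1=\psi(\xi W(hs))=\psi(\xi h^2s')=\psi(-(\xi h^2)'s).
$$
Hence $\|(\xi h^2)'\|<q^{-N'+\deg h}$. But $(\xi h^2)'$ has exact denominator $D_1^2$, so $\|(\xi h^2)'\|\geq q^{-2\Delta}$. It follows that $2\Delta>N'-\deg h$.

By \eqref{kernel}, the index of $W(A_{N'})$ in $A_{N'+\deg h}$ is $O(q^{N'/p})$. So $X$ is a union of $O(q^{N'/p})$ cosets of $\{\xi:|\xi|<q^{-N'-\deg h}\}$. Distinct fractions with denominators of degree $\Delta$ are at distance at least $q^{-2\Delta}$. When $2\Delta>N'-\deg h$, each coset thus contains $O(q^{2\Delta-N'})$ of them. Altogether, for the $D_1$ under consideration,
$$
\sum_{\deg D_1=\Delta}\frac{r(D_1)}{|D_1|}\ll q^{\Delta-(1-1/p)N'}.
$$
Summing \eqref{orth} over $D$ now gives $O_j(Nq^{-\eta N})$.

For the last claim, note that $(sP)'\equiv sP'\bmod P$ and $(sP^2)'\equiv2sPP'\bmod P^2$. As $p$ is odd, differentiation maps $A_{3\deg P}$ onto $A/P^2$. Since $W(hs)=h^2s'$, the linear map $x\mapsto MW(x)$ sends $A_{N'}$ onto $A/P^2$.
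\end{proof}

\subsection{The large prime factors}
Lemma~\ref{level} lets us prescribe a divisor of $w$ whose cofactor has degree slightly \textit{more} than $N/p$, whereas (i) asks for primes of degree slightly \textit{less} than $N/p$. We close the gap with an upper bound sieve, in the manner of Friedlander's work on shifted primes \cite{Friedlander}. In the rest of this section Lemma~\ref{FL} is applied with the density $1/|d|$, and implied constants depend only on $q$.

Fix an integer $r$ so large that $\alpha=2(1-1/p)/(3r)$ satisfies $\alpha\leq1/(4p)$ and $s_0\alpha\leq1/6$. Let $0<\eta\leq\alpha/8$. Let $\DD$ be the set of products $D$ of $r$ distinct primes, each of degree in $[\alpha N,2\alpha N]$, such that
$$
(1-1/p-2\eta)N\leq\deg D\leq(1-1/p-\eta)N.
$$
Choose the degrees of the first $r-1$ primes within $\alpha N/(4r)$ of $3\alpha N/2$. At least $\eta N-1$ degrees for the last prime then put $\deg D$ in the required range, and all of them lie in $[\alpha N,2\alpha N]$. Products with a repeated prime contribute $o(1)$. Hence, for large $N$,
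$$
\sum_{D\in\DD}\frac1{|D|}\geq c_2\eta,
$$
where $c_2>0$ does not depend on $\eta$.

A non-zero $w$ has degree at most $N+\deg h$, so it has at most $2^{2/\alpha}$ divisors in $\DD$. By \eqref{kernel}, we have $|\DD|\,\PP(w=0)=o(1)$. Lemma~\ref{level} therefore gives
\begin{equation}\label{lower}
\PP(w\neq0\text{ and }w\text{ has a divisor in }\DD)\geq2^{-2/\alpha}c_2\eta-o(1).
\end{equation}

Suppose that $w\neq0$ has a divisor $D\in\DD$, and also a prime factor $P$ of degree greater than $(1/p-\eta)N$. Then $P$ divides $w/D$, which has degree at most $(1/p+3\eta)N$. Hence
\begin{equation}\label{Prange}
(1/p-\eta)N<\deg P\leq(1/p+3\eta)N,
\end{equation}
and $w/(DP)$ has degree at most $4\eta N$. In particular, $w$ has no prime factor of degree strictly between $4\eta N$ and $\alpha N$.

For each $P$ in the range \eqref{Prange}, we sieve by these intermediate primes, using upper bound weights supported on $\deg d\leq N/6$. The resulting moduli $Pd$ are distinct, squarefree, and coprime to $M$. Their degrees are at most $(1/2+3\eta)N\leq(1-1/p-\eta)N$. By Lemmas~\ref{FL} and \ref{level}, the probability of the event just described is
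$$
\ll\frac{\eta}{\alpha}\sum_{P\text{ as in }\eqref{Prange}}\frac1{|P|}+o(1)\ll\frac{\eta^2}{\alpha}+o(1).
$$
This bound is quadratic in $\eta$, while \eqref{lower} is linear. We can thus fix $\eta$ and $\rho>0$ such that, for large $N$, the polynomial $w$ is non-zero and satisfies (i) with probability at least $2\rho$.

\subsection{The simple prime factor}
Let $0<\theta<\eta/2$. Sieving with weights supported on $\deg d\leq N/6$ shows that $w$ has no prime factor of degree in $[\theta N,\eta N/2]$ with probability $O(\theta/\eta)+o(1)$. By the second part of Lemma~\ref{level}, the square of some such prime divides $w$ with probability $o(1)$. If $\theta$ is small enough, (ii) therefore fails with probability less than $\rho$. This proves Proposition~\ref{PropSmooth}.

\section{Proof of Proposition~\ref{PropPos}}
We use the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK}. It states that, given $k$ and $\rho>0$, there is $t$ such that every subset of $\{1,\ldots,k\}^t$ of density at least $\rho/2$ contains a combinatorial line. Here a combinatorial line is obtained by fixing the coordinates outside a non-empty set $I$, and letting the coordinates in $I$ run together through $1,\ldots,k$. The usual averaging argument of Varnavides gives the following consequence.

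\begin{lemma}\label{recurrence}
There is $c_0=c_0(k,\rho)>0$ with the following property. Let $\phi_1,\ldots,\phi_k:Y\rightarrow Z$ be homomorphisms of finite abelian groups, and let $G\subset Z$ have density at least $\rho$. Then a proportion at least $c_0$ of the pairs $(z,a)\in Z\times Y$ satisfy $z+\phi_i(a)\in G$ for all $i$.
\end{lemma}

\begin{proof}
Choose $z\in Z$ and $a_1,\ldots,a_t\in Y$ uniformly and independently. The set of words $(i_1,\ldots,i_t)$ with $z+\sum_s\phi_{i_s}(a_s)\in G$ has expected density at least $\rho$. With probability at least $\rho/2$ it has density at least $\rho/2$, and then it contains a combinatorial line. So some fixed combinatorial line is contained in it with probability at least $c_0=\frac12\rho(k+1)^{-t}$. For this line, the pair $\left(z+\sum_{s\notin I}\phi_{i_s}(a_s),\ \sum_{s\in I}a_s\right)$ is uniformly distributed in $Z\times Y$.
\end{proof}

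For $k=2$, and hence for Theorem~\ref{THM1}, the Cauchy--Schwarz inequality already gives the lemma with $c_0=\rho^2$.

\begin{lemma}\label{manylines}
There is $j_0$ such that, for $j\geq j_0$ and every $j$-cell $C\subset\MM_n$, the average of $\Gamma_j(m,f)$ over $m$ and over $f\in C$ is at least $c_0/2$.
\end{lemma}

\begin{proof}
Write $C=f_0+Z_j(n)$ and $m=m_0+a$ with $a\in Z_j(\ell)$. Let $C^*=m_0f_0+Z_j(N)$, which is a $j$-cell in $\MM_N$. Since $af_0\in Z_j(N)$, we have $mC\subset C^*$. The group
$$
U=\{h(M_js)^p:s\in A_\ell\}
$$
lies in $hB$, and it lies in $Z_j(N)$ because $p\ell\leq n/40$.

Suppose that $m$ is squarefree. Then Frobenius is bijective on $A/m$, and $m$ is coprime to $hM_j$, so $U$ maps onto $A/m$. The multiples of $m$ in $Z_j(N)$ form the group $mZ_j(n)$. Hence $Z_j(N)=mZ_j(n)+U$. Adding a uniform element of $U$ to $mf$, with $f$ uniform in $C$, thus produces a uniform element $z$ of $C^*$. As $W$ vanishes on $U$, it follows from \eqref{key} that the tuples
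$$
\big(W(m(f+h_i))\big)_{i\leq k}\quad(f\in C)\qquad\text{and}\qquad\big(W(z+ah_i)\big)_{i\leq k}\quad(z\in C^*)
$$
have the same distribution.

Now apply Lemma~\ref{recurrence} with $Y=Z_j(\ell)$, $Z=Z_j(N)$, and $\phi_i(a)=ah_i$, taking $G$ to be the set of $x\in Z$ for which $W(m_0f_0+x)$ is $N$-friable. By Proposition~\ref{PropSmooth}, $G$ has density at least $\rho$. So all entries of the second tuple are $N$-friable for a proportion at least $c_0$ of the pairs $(z,a)$.

It remains to account for the first two conditions in \eqref{good}. No prime of degree at most $j$ divides $m$. If $d$ is coprime to $M_j$, then $d\mid m$ with probability at most $|d|^{-1}+O_j(q^{-\ell})$. Also, $C$ is equidistributed modulo each prime with $j<\deg P\leq\ell$. The probability that $m$ is not squarefree, or not coprime to $\Pi(f)$, is therefore at most
$$
(K+1)\sum_{\deg P>j}|P|^{-2}+O_j(q^{-\ell/2}).
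$$
This is less than $c_0/2$ when $j\geq j_0$ and $n$ is large.
\end{proof}

We can now prove the proposition. Suppose that $\Gamma_j(m,f)=1$, and consider the factors of $\omega_J$ on the line $f+\Lambda_m$.
\begin{itemize}
\item The factors with $\deg P\leq j$ are constant on the line, and their product is $\omega_j(f)$.
\item The factors with $P\mid m$ are constant and at least $1$, because $\gcd(m,\Pi(f))=1$.
\item The product of the remaining factors has mean $1$. Indeed, the corresponding primes are coprime to $hmM_j$ and have degree at most $J$. Frobenius is bijective modulo their product, so the line is equidistributed modulo that product.
\end{itemize}
Hence $\omega_J$ has mean at least $\omega_j(f)$ on the line. Both $\Gamma_j(m,\cdot)$ and $\sigma$ are constant on lines. Lemmas~\ref{cells} and \ref{manylines} now give
$$
\EE\,\Gamma_j\nu^{[J]}\sigma^2\geq\frac12\EE\,\Gamma_j\omega_J\sigma^2\geq\frac12\EE\,\Gamma_j\omega_j\sigma^2\geq\frac{c_0}{4}\EE\,\omega_j\sigma^2\geq\frac{c_0}{8}\EE\,\nu^{[j]}\sigma^2=\frac{c_0}{8}\EE\,\nu\sigma^2.
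$$

\section{Proof of Propositions~\ref{PropCancel} and \ref{PropSample}}
\subsection{Proof of Proposition~\ref{PropCancel}}
We first bound the sum over a single line, by differencing as in \cite{GR, HB}.

\begin{lemma}\label{vdC}
There is a constant $0<\delta<\theta$, independent of $j$, such that
$$
\EE_{x\in f+\Lambda_m}F(x)\one_{d\mid\Pi(x)}\ll q^{-2\delta n}
$$
whenever $\Gamma_j(m,f)=1$ and $d$ is monic of degree at most $\delta n$.
\end{lemma}

\begin{proof}
Write $x=f+hm^{p-1}(M_jt)^p$ with $t\in A_L$, and put $z_i=m(f+h_i)$. Since $m$ is squarefree and coprime to $x+h_i$, we have
$$
\mu(x+h_i)=\mu(m)\,\mu\big(z_i+h(mM_jt)^p\big).
$$
By Lemma~\ref{formula}, $F(x)$ is a constant in $\{0,\pm1\}$ times a product over primes $P$ dividing $W(z_1)\cdots W(z_k)$. The factor at $P$ is real, is bounded by $1$, and depends only on $t$ modulo $P$.

Let $P_0$ be a prime supplied by (ii) for $W(z_1)$. For large $n$ it does not divide $M_j$ or any difference of distinct shifts. It does not divide $m$ either, since $W(z_1)\equiv hm'f\bmod m$ and $hm'f$ is coprime to $m$. The factor at $P_0$ is
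$$
\varphi_0(t)=\chi_{P_0}\Big(\prod_{i\leq k}(z_i+\gamma t^p)^{e_i}\Big),\qquad\gamma=h(mM_j)^p,\quad e_i=v_{P_0}(W(z_i)).
$$
Here $e_1=1$, the $z_i$ are distinct modulo $P_0$, and $P_0\nmid\gamma$.

The other primes each have degree at most $(1/p-\eta)N$, and their total degree is at most $2kN$. We group them greedily into products of degree at most $(1/p-\eta)N$, and we add $d$ to the list of products. Up to the constant factor, the summand becomes $\varphi_0\varphi_1\cdots\varphi_r$, where $\varphi_s$ is $[-1,1]$-valued and periodic modulo some $Q_s$ with
$$
P_0\nmid Q_s,\qquad\deg Q_s\leq(1/p-\eta)N\qquad(1\leq s\leq r).
$$
Allowing $Q_s=1$, we may take $r$ to depend only on $p$ and $k$.

The function $\varphi_s$ is invariant under the subgroup $H_s=Q_sA_{L-\deg Q_s}$ of $A_L$. By the Cauchy--Schwarz inequality, any real function $\Phi$ on $A_L$ satisfies
$$
|\EE_t\,\Phi(t)\varphi_r(t)|^2\leq\EE_t\,|\EE_{t_r\in H_r}\Phi(t+t_r)|^2=\EE_{t_r\in H_r}\EE_t\,\Phi(t)\Phi(t+t_r).
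$$
Differencing preserves invariance under the other $H_s$, so we may repeat this step and obtain
$$
|\EE_t\,\varphi_0\varphi_1\cdots\varphi_r|^{2^r}\leq\EE_{t_1\in H_1,\ldots,t_r\in H_r}\EE_t\prod_{I\subset\{1,\ldots,r\}}\varphi_0\Big(t+\sum_{s\in I}t_s\Big).
$$
By \eqref{Llong} we have $L-\deg Q_s\geq\deg P_0$, so $A_L$ and each $H_s$ map onto $A/P_0$. Moreover, $t\mapsto\gamma t^p$ is an additive bijection of $A/P_0$. The right-hand side therefore equals
$$
\EE_{v,v_1,\ldots,v_r\bmod P_0}\ \chi_{P_0}\Big(\prod_I\prod_{i\leq k}\Big(v+z_i+\sum_{s\in I}v_s\Big)^{e_i}\Big).
$$
For all but a proportion $O(|P_0|^{-1})$ of the tuples $(v_1,\ldots,v_r)$, the polynomial in $v$ has $-z_1$ as a simple root. By Weil's bound the average is $O(|P_0|^{-1/2})=O(q^{-\theta n/2})$. The lemma follows with $\delta=\theta/2^{r+2}$.
\end{proof}

Apply Lemma~\ref{FL} to the primes of degree at most $y$, with $Y=n/u$ and $D=\delta n$, and put $\nu^{\pm}(f)=\sum_{d\mid\Pi(f)}\lambda_d^{\pm}$. Then
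$$
\EE\,|\nu^+-\one_{\RR(n,y)}|\leq\EE\,(\nu^+-\nu^-)\ll\exp(-\delta u)V(y).
$$
The functions $\Gamma_j(m,\cdot)$ and $\sigma$ are constant on lines, and $\nu^+$ involves $O(q^{\delta n})$ moduli $d$. Lemma~\ref{vdC} thus gives $\EE\,\Gamma_j\nu^+F\sigma\ll q^{-\delta n}$. By Lemma~\ref{cells},
$$
\EE\,\Gamma_j\nu F\sigma\ll\exp(-\delta u)+n^Kq^{-\delta n}\ll\exp(-\delta u)
$$
for large $n$, as required.

\subsection{Proof of Proposition~\ref{PropSample}}
We identify $\MM_n$ with $A_n$ by subtracting $T^n$, and we write $\widehat{\varphi}(\xi)=\EE_x\varphi(x)\psi(-\xi x)$. Sums over $\xi$ run over the distinct characters of $A_n$. Define the \textit{height} of a character to be the least integer $r\geq0$ for which it has a representative
$$
\xi=\frac{a}{Q}+\beta,\qquad a\in A,\quad Q\text{ monic},\quad\deg Q\leq r,\quad|\beta|<q^{r-n}.
$$
Every height is at most $n$. A character of height at most $J$ is trivial on $Z_J(n)$.

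Let $\pi(\xi)$ be the proportion of $m\in m_0+Z_j(\ell)$ for which the character $\xi$ is trivial on $\Lambda_m$. Since $\Gamma_j(m,\cdot)$ is constant on cosets of $\Lambda_m$, the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{parseval}
\left|\EE\,\Gamma_j(\varphi-\varphi^{[J]})\right|^2\leq\EE_{m,f}\left|\EE_{x\in f+\Lambda_m}(\varphi-\varphi^{[J]})(x)\right|^2\leq\sum_{\mathrm{height}(\xi)>J}\pi(\xi)|\widehat{\varphi}(\xi)|^2.
\end{equation}
We will show that $\pi$ decays exponentially in the height, while the Fourier mass of $\varphi$ grows only polynomially. The latter statement is a simple form of the restriction estimates for sifted sets in \cite{GT}.

\begin{lemma}\label{restriction}
If $|\varphi|\leq2\nu$ and $r\geq0$, then $\sum_{\mathrm{height}(\xi)\leq r}|\widehat{\varphi}(\xi)|^2\ll(r+1)^K$.
\end{lemma}

\begin{proof}
Let $\Phi(x)=\sum_{\mathrm{height}(\xi)\leq r}\widehat{\varphi}(\xi)\psi(\xi x)$. The sum in question is
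$$
\EE|\Phi|^2=\EE\,\varphi\overline{\Phi}\leq2(\EE\,\nu|\Phi|^2)^{1/2}.
$$
It thus suffices to prove that $\EE\,\nu|\Phi|^2\ll V(r)^{-1}\EE|\Phi|^2$. For $r\geq y$ this follows from $\nu\ll V(y)^{-1}$.

For $r<y$, take the weights $\lambda_d^+$ of Lemma~\ref{FL} for the primes with $r<\deg P\leq y$, with $D=n/4$. Then $\nu(f)\ll V(y)^{-1}\sum_{d\mid\Pi(f)}\lambda_d^+$. Each term in the expansion of $|\Phi|^2$ depends only on the coefficients of $f$ of degree at least $n-r$, and on $f$ modulo a product $Q_1Q_2$ with $\deg Q_1,\deg Q_2\leq r$. These data are independent of $f$ modulo $d$, because $\gcd(d,Q_1Q_2)=1$ and $\deg(dQ_1Q_2)\leq n-r$. Hence $\EE\,\one_{d\mid\Pi}|\Phi|^2=g(d)\EE|\Phi|^2$. Finally, $\sum_d\lambda_d^+g(d)\ll V(y)/V(r)$.
\end{proof}

For the decay of $\pi$ we need an analogue of a lemma of Vinogradov.

\begin{lemma}\label{vino}
Let $s\in\{1,p\}$ and $\zeta\in\FF_q((1/T))$. Let $D,H,w$ be integers with $0\leq w<H$ and $D>p(2w+1)$. Suppose that $\|\zeta x^s\|<q^{-D}$ for at least $q^{H-w}$ elements $x\in A_H$. Then there is a monic $Q$ with $\deg Q\leq pw$ and
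$$
\|Q\zeta\|<q^{-D-sH+p(2w+1)}.
$$
\end{lemma}

\begin{proof}
The $x$ in question form an $\FF_q$-subspace $U$ of $A_H$ of codimension at most $w$. So for each $i$ with $0\leq i<H-w$, the space $U$ contains an element of degree between $i$ and $i+w$. Take a monic $x_0\in U$ of degree at most $w$, and let $Q=x_0^s$. Let $\beta$ be the fractional part of $Q\zeta$. We may assume that $\beta\neq0$, so that $|\beta|=q^{-G}$ with $G>D$. All $x\in U$ satisfy
$$
\|\beta x^s\|=\|Q\zeta x^s\|<q^{sw-D}.
$$
Put $i=\lceil(G-D)/s\rceil+w$. If $i<H-w$, then some $x\in U$ has $i\leq\deg x\leq i+w$. For this $x$ we have $q^{sw-D}\leq|\beta x^s|\leq q^{s(2w+1)-D}<1$, a contradiction. Hence $i\geq H-w$, which gives $G>D+sH-s(2w+1)$.
\end{proof}

\begin{lemma}\label{weyl}
There is a constant $\kappa>0$ such that $\pi(\xi)\ll_jq^{-\kappa\,\mathrm{height}(\xi)}$.
\end{lemma}

\begin{proof}
Suppose that $\pi(\xi)\geq q^{-w}$ for an integer $w\geq1$. We must show that $\xi$ has height $O(w)+O_j(1)$. Since heights are at most $n$, we may assume that $w/n$ is less than a small constant.

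Put $H=\ell-j-\deg M_j$, so that $H\gg n$ and $pL+(p-1)H=n+O_j(1)$. By orthogonality,
$$
\pi(\xi)=\EE_{t\in A_L}\EE_{x\in A_H}\,\psi\big(\xi hM_j^pt^p(m_0+M_jx)^{p-1}\big).
$$
Apply H\"older's inequality in $t$, and Weyl differencing $p-1$ times in $x$. As $(p-1)!=-1$ in $\FF_q$, we find that
$$
\pi(\xi)^{2^{p-1}}\leq\EE_{t\in A_L}\EE_{x_1,\ldots,x_{p-1}\in A_H}\,\psi(\zeta t^px_1\cdots x_{p-1}),\qquad\zeta=-\xi hM_j^{2p-1}.
$$

We claim that for each $i=p-2,\ldots,0$ there is a monic $Q$ of degree $O(w)$ such that
\begin{equation}\label{induct}
\|Q\zeta t^px_1\cdots x_i\|<q^{-(p-1-i)H+O(w)}
\end{equation}
for a proportion at least $q^{-O(w)}$ of the tuples $(t,x_1,\ldots,x_i)$. For $i=p-2$ this follows, with $Q=1$, by averaging over $x_{p-1}$. Suppose that it holds for some $i\geq1$. Then, for a proportion $q^{-O(w)}$ of the tuples $(t,x_1,\ldots,x_{i-1})$, inequality \eqref{induct} holds for a proportion $q^{-O(w)}$ of the $x_i$. Apply Lemma~\ref{vino} with $s=1$ to each such tuple; its size hypotheses hold because $w/n$ is small. There are only $q^{O(w)}$ possibilities for the resulting multiplier, so one multiplier serves for a proportion $q^{-O(w)}$ of the tuples. This proves the claim for $i-1$.

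Finally, apply Lemma~\ref{vino} with $s=p$ to the case $i=0$. It gives a monic $Q$ of degree $O(w)$ with
$$
\|QhM_j^{2p-1}\xi\|<q^{-(p-1)H-pL+O(w)}=q^{-n+O(w)+O_j(1)}.
$$
So $\xi$ has height $O(w)+O_j(1)$.
\end{proof}

By Lemmas~\ref{restriction} and \ref{weyl}, the right-hand side of \eqref{parseval} is
$$
\ll_j\sum_{r>J}q^{-\kappa r}(r+1)^K,
$$
uniformly in $n$, $y$, and $u$. This is at most $\tau^2$ once $J$ is large in terms of $j$ and $\tau$. Proposition~\ref{PropSample} follows, and with it Theorems~\ref{THM1} and \ref{THM2}.

\end{document}
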